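\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\eff}{\overline{\operatorname{Eff}}}
\DeclareMathOperator{\nef}{Nef}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\title{An irrational nef threshold for the cotangent bundle of a K3 surface}
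\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the nef threshold of the cotangent bundle of a very general K3 surface of degree six is $\sqrt5-1$. So the nef cone of the projectivised cotangent bundle of a K3 surface of Picard number one need not be rational, which answers a question of Gounelas--Ottem. It follows that the ring of twisted symmetric differentials is not finitely generated. The proof is by specialisation to characteristic two. The method also gives the nef cone, the pseudoeffective cone and the volume function for very general complete intersections of type $(2,q+1)$ in $\PP^4$, for every prime power $q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cotangent bundle of a complex projective K3 surface $S$ is stable, but it has no symmetric differentials \cite{Kob} and is not pseudoeffective \cite{Nak}. Its failure to be positive is measured by the cones of divisors of the threefold $\PP(\Omega^1_S)$. Let $L$ be the tautological class and $H$ the pullback of a polarisation. If $S$ has Picard number one, then
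\[
\eff(\PP(\Omega^1_S))=\langle H,\,L+\alpha_eH\rangle,\qquad
\nef(\PP(\Omega^1_S))=\langle H,\,L+\alpha_nH\rangle
\]
for two real numbers $\alpha_e$ and $\alpha_n$, the pseudoeffective and nef thresholds of $\Omega^1_S$. All the values computed so far are rational, and this paper is concerned with the following question.

\begin{question}[Gounelas--Ottem {\cite[\S5.2]{GO}}]\label{q:main}
Are these two cones rational polyhedral for every K3 surface of Picard number one?
\end{question}

The answer is no. We obtain it by determining the nef cone in degree six, which was posed as a separate problem in the same place.

\begin{thmA}
Let $(S,\cO_S(1))$ be a very general complex polarised K3 surface of degree six. Then
\[
\nef(\PP(\Omega^1_S))=\bigl\langle H,\ L+(\sqrt5-1)H\bigr\rangle .
\]
The same equality holds for some K3 surfaces of degree six and geometric Picard number one which are defined over number fields.
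\end{thmA}

In concrete terms, if $\nu\colon C\to S$ is a non-constant map from a smooth projective curve, then every line bundle quotient $M$ of $\nu^*\Omega^1_S$ satisfies
\[
\deg M>(1-\sqrt5)\deg\nu^*\cO_S(1),
\]
and the constant is optimal. The irrationality is also visible in the twisted symmetric differentials: we show in Corollary~\ref{cor:ring} that
\[
h^0\bigl(S,\Sym^{5n}\Omega^1_S\otimes\cO_S(6n)\bigr)\sim(22+10\sqrt5)\,n^3 .
\]
Hence these differentials do not form a finitely generated ring, and $\PP(\Omega^1_S)$ is not a Mori dream space.

Let us compare this with what was known. Gounelas and Ottem \cite{GO} viewed $\PP(\Omega^1_S)$ as a divisor in the Hilbert square $S^{[2]}$, whose cones were found by Bayer--Macr\`i \cite{BM}, and in this way computed one or both thresholds in infinitely many degrees. Baltes \cite{Bal} extended their result on $\alpha_e$, so that at least one threshold is known in each degree. Every threshold obtained like this comes from a boundary ray of a cone of $S^{[2]}$, and is therefore rational. Where the Hilbert square does not give the answer, only estimates were available. In degree six these were $\frac65<\alpha_n<\frac43$, with $\alpha_e=1$ \cite[\S4]{GO}. In degree two, Anella--H\"oring \cite{AH2} proved that $1.772<\alpha_e<1.796$. The same authors \cite{AH1} found the thresholds for very general non-projective K3 surfaces, which contain no curves. On a projective surface the difficulty is precisely to control curves of all degrees at once.

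Theorem~A is the case $q=2$ of a more general result. For $q>2$ the surfaces in it are of general type.

\begin{thmB}
Let $q\ge2$ be a prime power, and put $d=2(q+1)$ and $\tau=\sqrt{q^2+1}-q$. Let $S\subset\PP^4_\CC$ be a very general complete intersection of type $(2,q+1)$. Then
\[
\eff(\PP(\Omega^1_S))=\langle H,\ L+H\rangle,\qquad
\nef(\PP(\Omega^1_S))=\langle H,\ L+(1+\tau)H\rangle ,
\]
and for $0\le s\le\tau$ we have
\[
\vol\bigl(L+(1+s)H\bigr)=\frac{d\,(q+2\tau)}{\tau^2}\,s^3 .
\]
\end{thmB}

Here is the idea for $q=2$, where $S$ is the intersection of a quadric and a cubic. The tangent lines of $S$ which lie on the quadric form a surface $\Sigma\in|2L+2H|$, and the problem is to bound the classes of curves on $\Sigma$. Such a line meets $S$ in a divisor $2x+y$, so there are two maps $\Sigma\to S$, given by $x$ and by $y$. The first is a double cover, and its involution acts on curve classes as a reflection. The second has degree eight. Now specialise the cubic to the Fermat cubic in characteristic two. The second map becomes so inseparable that its fibres have at most two points, and exchanging them gives a second reflection. The two reflections generate an infinite dihedral group, which forces the cone of curves to be bounded by two irrational eigenlines. As ampleness is an open condition, the resulting bound lifts to characteristic zero.

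Producing irrational nef cones from a pair of involutions is a classical idea; see Wehler \cite{Weh}, and Oguiso \cite{Ogu} in higher dimensions. The point here is that the second involution is needed only on a special fibre in characteristic $p$, and only up to purely inseparable maps. The properties of the Fermat hypersurface of degree $q+1$ that we use are well known \cite{BC,Che}, and we reprove them. The passage from an irrational cone to an irrational volume goes back to Cutkosky \cite{Cut}.

Section~\ref{s:prelim} contains the geometry valid in all characteristics. In Section~\ref{s:cones} we construct the second reflection and prove Theorem~B, and in Section~\ref{s:examples} we return to K3 surfaces. We do not determine the missing cones of K3 surfaces in other degrees; these are discussed in Section~\ref{s:questions}.

\medskip
\noindent\textbf{Notation.} For a vector bundle $\mathcal E$, the space $\PP(\mathcal E)$ parameterises one-dimensional quotients. Subbundles have locally free quotient. By a curve $C$ we mean a smooth connected projective curve. The closed cone spanned by two classes is written $\langle A,B\rangle$.

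\section{Preliminaries}\label{s:prelim}

In this section $k$ is an algebraically closed field of any characteristic and $q\ge2$ is any integer. Let $V=k^5$ and let $\PP^4$ be the space of lines in $V$. Let $Q$ be a quadratic form on $V$ defining a smooth quadric, with polar form
\[
b(x,z)=Q(x+z)-Q(x)-Q(z).
\]
The differential of $Q$ at $x$ is $b(x,\cdot)$. We will use that
\begin{equation}\label{eq:noplane}
\text{$Q$ does not vanish identically on any three-dimensional subspace of $V$.}
\end{equation}
Indeed, otherwise $Q=l_1l_2+l_3l_4$ for some linear forms $l_i$, and the quadric is singular at a common zero of the $l_i$.

Let $F$ be a form of degree $q+1$ such that $S=\{Q=F=0\}$ is a smooth surface. It has degree $d=2(q+1)$. Put $E=\PP(\Omega^1_S)$, let $L=\cO_E(1)$, and let $H$ be the pullback of $\cO_S(1)$. Whatever the Picard number of $S$, we write $\alpha_e$ (resp.\ $\alpha_n$) for the least real number $\alpha$ such that $L+\alpha H$ is pseudoeffective (resp.\ nef).

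The normal bundle sequence gives $\omega_S=\cO_S(q-2)$ and $c_2(S)=(q^2-q+2)d$. So
\[
H^3=0,\qquad L\cdot H^2=d,\qquad L^2\cdot H=(q-2)d,\qquad L^3=K_S^2-c_2(S)=(2-3q)d .
\]
It is more convenient to work with $G=L+H$, for which
\begin{equation}\label{eq:numbers}
G\cdot H^2=d,\qquad G^2\cdot H=qd,\qquad G^3=-d .
\end{equation}

\subsection{Two reflections}

On $\Lambda=\RR H\oplus\RR G$ consider the bilinear form $(A,B)=\frac1d\,A\cdot B\cdot G$. By \eqref{eq:numbers},
\[
(H,H)=1,\qquad (H,G)=q,\qquad (G,G)=-1 .
\]
Let $\tau=\sqrt{q^2+1}-q$ be the positive root of $\tau^2+2q\tau=1$, and define
\[
N=G+\tau H,\qquad N'=\tau^{-1}H-G,\qquad R=H+(q+1)G .
\]
Then
\[
(N,N)=(N',N')=0,\qquad (H,N)=(H,N')=\sqrt{q^2+1},\qquad (R,R)=q^2,\qquad (R,G)=-1 .
\]
Since $N+N'=(\tau+\tau^{-1})H$, we also have $(N,N')>0$.

For $A\in\Lambda$ with $(A,A)>0$, let
\[
s_A(\gamma)=2\,\frac{(A,\gamma)}{(A,A)}\,A-\gamma
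\]
be the orthogonal reflection which fixes $A$. The classes $s_H\gamma$ and $s_R\gamma$ are characterised by
\begin{align}
(H,s_H\gamma)&=(H,\gamma), & (G,s_H\gamma)&=2q\,(H,\gamma)-(G,\gamma),\label{eq:sH}\\
(R,s_R\gamma)&=(R,\gamma), & (G,s_R\gamma)&=-\frac{2}{q^2}\,(R,\gamma)-(G,\gamma).\label{eq:sR}
\end{align}

\begin{lemma}\label{lem:dihedral}
Let $\cC\subset\Lambda$ be a subset which is stable under $s_H$ and $s_R$. If $(H,\gamma)\ge0$ for all $\gamma\in\cC$, then $(N,\gamma)\ge0$ for all $\gamma\in\cC$.
\end{lemma}

\begin{proof}
If $A=uN+u'N'$ has positive square, then $uu'>0$ and $s_A$ exchanges $uN$ with $u'N'$. Thus $s_H$ exchanges $N$ with $N'$, while $s_R$ exchanges $N$ with $\lambda N'$ for some $\lambda>0$. Here $\lambda\neq1$, because $R$ is not proportional to $H$. The composition $s_Hs_R$ multiplies $N$ by $\lambda$ and $N'$ by $\lambda^{-1}$.

Let $\gamma=aN+a'N'\in\cC$. Applying the hypothesis to $(s_Hs_R)^n\gamma$ gives $a\lambda^n+a'\lambda^{-n}\ge0$ for all $n\in\ZZ$. Hence $a,a'\ge0$, and $(N,\gamma)=a'(N,N')\ge0$.
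\end{proof}

\subsection{Tangent lines on the quadric}

A point of $E$ is a point of $S$ together with a tangent line there. So $E$ carries a flag of subbundles
\[
X\subset U\subset T\subset V\otimes\cO_E
\]
of ranks one, two and three, whose fibres are the affine cones over the point, the tangent line and the tangent plane. The bundle $T$ is the kernel of the surjection $(dQ,dF)\colon V\otimes\cO_E\to\cO_E(H)\oplus\cO_E(qH)$, and $T/X$ is the pullback of $T_S(-1)$. Therefore
\begin{equation}\label{eq:flag}
X=\cO_E(-H),\qquad U/X=\cO_E(-G),\qquad \det(T/X)=\cO_E(-qH).
\end{equation}

As $Q|_X=0$ and $b(X,T)=0$, the form $Q$ descends to $T/X$. By \eqref{eq:noplane} it is non-zero on every fibre. Its restriction to $U/X$ is thus a non-zero section of $\cO_E(2G)$, and we let
\[
\Sigma\in|2G|
\]
be its divisor of zeros. This surface parameterises the tangent lines contained in the quadric. The twisted symmetric differential attached to a quadric is well known; see \cite{BD}. We will not need $\Sigma$ to be reduced or irreducible.

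\begin{lemma}\label{lem:thresholds}
If $N|_\Sigma$ is nef, then $N$ is nef on $E$, and $\alpha_e=1$ and $\alpha_n=1+\tau$.
\end{lemma}

\begin{proof}
Both $G$ and $H$ have non-negative degree on a curve whose image is not contained in $\Sigma$. So $N=G+\tau H$ is nef. For $0\le s<\tau$ we have
\[
(G+sH)^2\cdot\Sigma=2d\,(s^2+2qs-1)<0,
\]
so $G+sH$ is not nef. This gives $\alpha_n=1+\tau$. Next,
\begin{equation}\label{eq:N2}
N^2\cdot G=0,\qquad N^2\cdot H=(q+2\tau)d>0 .
\end{equation}
Hence $N^2\cdot(G-\epsilon H)<0$ for $\epsilon>0$, and $G-\epsilon H$ is not pseudoeffective. Since $2G$ is effective, $\alpha_e=1$.
\end{proof}

To a morphism $f\colon C\to\Sigma$ from a curve we attach the class $\gamma_f\in\Lambda$ defined by
\[
(A,\gamma_f)=\deg f^*A\qquad\text{for all }A\in\Lambda .
\]
From now on $\cC\subset\Lambda$ denotes the set of all positive real multiples of such classes. We have $(H,\cdot)\ge0$ on $\cC$, and $N|_\Sigma$ is nef exactly when $(N,\cdot)\ge0$ on $\cC$. By Lemma~\ref{lem:dihedral}, it is enough to find a situation in which $\cC$ is stable under both reflections.

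Each reflection will come from passing from one root of a binary quadratic form to the other.

\begin{lemma}\label{lem:otherroot}
Let $P$ be a vector bundle of rank two on a curve $C$, with a quadratic form $Q\in H^0(C,\Sym^2P^\vee)$ which is non-zero on every fibre. Suppose that $Q$ vanishes on a line subbundle $M\subset P$. Then $Q$ vanishes on a line subbundle $M'\subset P$ with
\[
\deg M'=2\deg P-\deg M .
\]
\end{lemma}

\begin{proof}
By the exact sequence
\[
0\to(P/M)^\vee\otimes P^\vee\to\Sym^2P^\vee\to M^{-2}\to0,
\]
the form $Q$ is the product of the projection $P\to P/M$ and a linear map $\mu\colon P\to(P/M)^\vee$. The map $\mu$ is non-zero on every fibre because $Q$ is. So $M'=\ker\mu$ is a line subbundle, and its degree is $\deg P+\deg(P/M)$.
\end{proof}

The case $M'=M$ is allowed, and the characteristic plays no role.

\begin{proposition}\label{prop:first}
The set $\cC$ is stable under $s_H$.
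\end{proposition}

\begin{proof}
Let $f\colon C\to\Sigma$, and put $h=(H,\gamma_f)$ and $g=(G,\gamma_f)$. By \eqref{eq:flag}, the bundles $P=f^*(T/X)$ and $M=f^*(U/X)$ have degrees $-qh$ and $-g$. Lemma~\ref{lem:otherroot} gives a subbundle $M'\subset P$ of degree $g-2qh$ on which $Q$ vanishes. It defines a morphism $f'\colon C\to\Sigma$ with the same projection to $S$ as $f$. Then $(H,\gamma_{f'})=h$ and $(G,\gamma_{f'})=2qh-g$, so $\gamma_{f'}=s_H\gamma_f$ by \eqref{eq:sH}.
\end{proof}

\section{The cones of divisors of $\PP(\Omega^1_S)$}\label{s:cones}

From now on $q$ is a power of a prime $p$. Until \S\ref{ss:lift} we take $k=\overline{\FF}_p$.

\subsection{Quadric sections of the Fermat hypersurface}

Set
\[
\beta(x,z)=\sum_{i=0}^4x_i^qz_i,\qquad F(x)=\beta(x,x)=\sum_{i=0}^4x_i^{q+1}.
\]
The pairing $\beta$ is $q$-linear in the first variable and linear in the second, so
\begin{equation}\label{eq:expand}
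F(sx+tz)=s^{q+1}\beta(x,x)+s^qt\,\beta(x,z)+st^q\beta(z,x)+t^{q+1}\beta(z,z).
\end{equation}
Two facts follow. The differential of $F$ at $x$ is $\beta(x,\cdot)$. And $F$ vanishes on a two-dimensional subspace $W\subset V$ if and only if $\beta(W,W)=0$.

We call a quadratic form $Q$ \emph{admissible} if, with $S=\{Q=F=0\}$, the following hold:
\begin{enumerate}[(i)]
\item the quadric $\{Q=0\}$ is smooth;
\item for every $[x]\in S$, the linear form $b(x,\cdot)$ is not a multiple of $z\mapsto\sum x_i^qz_i$;
\item for every $[x]\in S$, the linear form $b(x,\cdot)$ is not a multiple of $z\mapsto\sum x_i^{1/q}z_i$;
\item $S$ contains no line.
\end{enumerate}
Condition (ii) says that $S$ is a smooth surface, so Section~\ref{s:prelim} applies to it.

\begin{lemma}\label{lem:admissible}
A general quadratic form on $V$ is admissible.
\end{lemma}

\begin{proof}
Condition (i) is open and holds for $x_0^2+x_1x_2+x_3x_4$.

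Fix a vector $x\neq0$ and a linear form $l\ne0$ with $l(x)=0$. The conditions $Q(x)=0$ and $b(x,\cdot)\in k\,l$ define a linear subspace of codimension four in the space of quadratic forms. Indeed, choose coordinates with $x=(1,0,0,0,0)$ and $l=x_1$; the conditions then say that $x_0^2$, $x_0x_2$, $x_0x_3$ and $x_0x_4$ do not occur in $Q$. For (ii) and (iii) respectively, the pairs $(x,l)$ to be considered are
\[
\Bigl((w_i),\ \sum w_i^qz_i\Bigr)\qquad\text{and}\qquad\Bigl((w_i^q),\ \sum w_iz_i\Bigr),
\]
where $[w]$ runs over the threefold $\{F=0\}$. In both cases $l(x)=F(w)=0$. Since $4>3$, a general $Q$ satisfies (ii) and (iii).

The lines on $\{F=0\}$ are the points of the subscheme of the Grassmannian defined by $\beta(W,W)=0$. Over $k[\epsilon]/(\epsilon^2)$ we have
\[
\beta(u+\epsilon v,\,u'+\epsilon v')=\beta(u,u')+\epsilon\,\beta(u,v').
\]
So the tangent space of this subscheme at $W$ is $\operatorname{Hom}(W,W^\perp/W)$, where $W^\perp=\{z:\beta(W,z)=0\}$ has dimension three. The lines therefore form a family of dimension at most two. Vanishing on a given line imposes three conditions on $Q$, so a general $Q$ satisfies (iv).
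\end{proof}

\subsection{The second reflection}

Fix an admissible $Q$. By \eqref{eq:expand}, a line on the quadric which is tangent to $S$ at $[x]$ meets $\{F=0\}$ in a divisor $q[x]+[y]$. We first describe the residual point $[y]$ in families. Given $f\colon C\to\Sigma$, we write $X_f\subset U_f$ for the pullbacks of $X\subset U$.

\begin{lemma}\label{lem:residual}
There is a unique line subbundle $Y_f\subset U_f$ with $\beta(U_f,Y_f)=0$. It defines a morphism $C\to S$, and
\[
\deg Y_f=-(R,\gamma_f),\qquad \deg(U_f/Y_f)=q\,(G,\gamma_f).
\]
\end{lemma}

\begin{proof}
The lines are tangent to $\{F=0\}$, so $\beta(X_f,U_f)=0$. Since $\beta$ is $q$-linear in its first variable, $y\mapsto\beta(\cdot,y)$ defines an $\cO_C$-linear map
\[
U_f\longrightarrow(U_f/X_f)^{-q}=f^*\cO_E(qG).
\]
If this map vanished on some fibre, then both $F$ and $Q$ would vanish on the corresponding line, contrary to (iv). So it is surjective, and $Y_f$ is its kernel. From $\det U_f=f^*\cO_E(-H-G)$ we get $Y_f=f^*\cO_E(-R)$. Finally $Q$ vanishes on $Y_f\subset U_f$, and so does $F$, because $\beta(Y_f,Y_f)=0$.
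\end{proof}

The key observation is that, for fixed $y$, the condition $\beta(z,y)=0$ on $z$ is the $q$-th power of a linear equation. So the lines with residual point $[y]$ lie in a plane, and this plane cuts the quadric in just two lines, counted with multiplicity.

\begin{proposition}\label{prop:second}
If $Q$ is admissible, then $\cC$ is stable under $s_R$.
\end{proposition}

\begin{proof}
Let $f\colon C\to\Sigma$. At any stage we may replace $C$ by its cover with function field $k(C)^{1/q}$, and pull back all bundles. This multiplies $\gamma_f$ and all degrees by $q$, which is harmless as $\cC$ is stable under positive scalars. We write
\[
Y=Y_f,\qquad r=(R,\gamma_f),\qquad g=(G,\gamma_f).
\]

\emph{Step 1: the plane.} Let $y\in k(C)^5$ generate $Y$ at the generic point. After a cover we have $y_i=w_i^q$ with $w_i\in k(C)$. The $w_i$ define a morphism $w\colon C\to\PP^4$, whose composition with the coordinatewise $q$-th power map is the morphism defined by $Y$. So $w^*\cO(1)$ has degree $r/q$. Consider the map
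\[
V\otimes\cO_C\longrightarrow Y^\vee\oplus w^*\cO(1),\qquad z\longmapsto\Bigl(b(y,z),\ \sum w_iz_i\Bigr).
\]
It is surjective on every fibre by (iii). Its kernel $T'$ is therefore a subbundle of rank three and degree $-r-r/q$. As $(\sum w_iz_i)^q=\beta(z,y)$, a local section $z$ of $V\otimes\cO_C$ lies in $T'$ if and only if
\begin{equation}\label{eq:plane}
b(y,z)=0\qquad\text{and}\qquad\beta(z,y)=0 .
\end{equation}
Sections of $U_f$ satisfy the first equation because $Q|_{U_f}=0$, and the second by the definition of $Y$. Hence $Y\subset U_f\subset T'$.

\emph{Step 2: the other line.} The form $Q$ descends to $P=T'/Y$, and it is non-zero on every fibre by \eqref{eq:noplane}. It vanishes on $M=U_f/Y$. By Step~1 and Lemma~\ref{lem:residual}, we have $\deg P=-r/q$ and $\deg M=qg$. So Lemma~\ref{lem:otherroot} gives a rank two subbundle $U'$ with
\begin{equation}\label{eq:otherline}
Y\subset U'\subset T',\qquad Q|_{U'}=0,\qquad \deg(U'/Y)=-\frac{2r}{q}-qg .
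\end{equation}
By \eqref{eq:plane} we have $\beta(U',Y)=0$.

\emph{Step 3: its point of tangency.} Complete $y$ to a basis $y,z$ of $U'$ at the generic point. The functions $\beta(y,z)$ and $\beta(z,z)$ are not both zero: otherwise $\beta(U',U')=0$, and the fibres of $U'$ would give lines on $S$. After a further cover we can write $\beta(y,z)=a^q$ and $\beta(z,z)=c^q$. The non-zero vector $x'=cy-az$ satisfies
\[
\beta(x',y)=0,\qquad \beta(x',z)=c^qa^q-a^qc^q=0 .
\]
Let $X'\subset U'$ be the line subbundle generically spanned by $x'$. Then $\beta(X',U')=0$, and also $b(X',U')=0$ since $Q|_{U'}=0$. So $F$ and $Q$ vanish on $X'$, and their differentials along $X'$ vanish on $U'$. In other words, the flag $X'\subset U'$ is a family of points of $S$ with tangent lines lying on the quadric. It defines a morphism $f'\colon C\to\Sigma$.

\emph{Step 4: the class of $f'$.} Since $\beta(U',Y)=0$, the uniqueness in Lemma~\ref{lem:residual} shows that $Y_{f'}=Y$. That lemma and \eqref{eq:otherline} now give
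\[
(R,\gamma_{f'})=r,\qquad (G,\gamma_{f'})=\frac1q\deg(U'/Y)=-\frac{2r}{q^2}-g .
\]
By \eqref{eq:sR}, $\gamma_{f'}=s_R\gamma_f$.
\end{proof}

\begin{theorem}\label{thm:charp}
If $Q$ is admissible, then the surface $S=\{Q=\sum x_i^{q+1}=0\}$ over $\overline{\FF}_p$ has $\alpha_e=1$ and $\alpha_n=1+\tau$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:first} and~\ref{prop:second}, Lemma~\ref{lem:dihedral} applies to $\cC$. So $N|_\Sigma$ is nef, and Lemma~\ref{lem:thresholds} gives the result.
\end{proof}

\subsection{Lifting to characteristic zero}\label{ss:lift}

Consider the affine space over $\ZZ$ of all pairs $(Q,F)$ of forms of degrees $2$ and $q+1$ in five variables. Let $\cB$ be the open subscheme where $\{Q=0\}$ is a smooth threefold and $\{Q=F=0\}$ is a smooth surface. It is irreducible. We call a closed point of $\cB$ \emph{admissible} if it underlies a pair $(Q,\sum x_i^{q+1})$ over $\overline{\FF}_p$ with $Q$ admissible. Such points exist by Lemma~\ref{lem:admissible}.

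\begin{theorem}\label{thm:lift}
Let $\xi\in\cB$ be a point whose closure contains an admissible point. Then the surface corresponding to any geometric point over $\xi$ has $\alpha_e=1$ and $\alpha_n=1+\tau$.
\end{theorem}

\begin{proof}
The threefolds $E$ form a smooth projective family over $\cB$, on which $L$ and $H$ are defined. Let $\xi_0$ be an admissible point in the closure of $\xi$, and let $\alpha>1+\tau$ be rational. On the geometric fibre over $\xi_0$, the class $L+\alpha H$ lies strictly between the nef class $N$ and the ample class $L+mH$, for $m\gg0$. So it is ample there. By \cite[Th\'eor\`eme 4.7.1]{EGA} it is ample on all fibres over an open neighbourhood of $\xi_0$, and every such neighbourhood contains $\xi$. Letting $\alpha$ decrease to $1+\tau$, we find that $N$ is nef on the geometric fibres over $\xi$. Now apply Lemma~\ref{lem:thresholds}.
\end{proof}

\begin{proof}[Proof of Theorem B]
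The coefficients of a very general complex pair $(Q,F)$ are algebraically independent over $\QQ$, so the pair lies over the generic point of $\cB$. Theorem~\ref{thm:lift} gives the two thresholds. They determine the cones, because $S$ has Picard number one by the Noether--Lefschetz theorem.

It remains to compute the volume of $D=G+sH$. By continuity we may assume that $s$ is rational and $0<s<\tau$. By \eqref{eq:N2},
\[
N^3=\tau(q+2\tau)d>0,\qquad D\cdot N^2=\frac s\tau\,N^3 .
\]
Since $D=\frac s\tau N+(1-\frac s\tau)G$ and $2G$ is effective, $D$ is big and $\vol(D)\ge(s/\tau)^3N^3$. Conversely, let $\epsilon>0$. By Fujita's approximation theorem \cite[Theorem 11.4.4]{Laz}, there are a projective birational morphism $\mu\colon E'\to E$ and an ample $\QQ$-divisor $A$ on $E'$ with $\mu^*D-A$ effective and $A^3>\vol(D)-\epsilon$. The Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{Laz} gives
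\[
A^3\,(N^3)^2\le\bigl(A\cdot(\mu^*N)^2\bigr)^3\le(D\cdot N^2)^3=(s/\tau)^3(N^3)^3 .
\]
Letting $\epsilon\to0$, we obtain $\vol(D)=(s/\tau)^3N^3=d(q+2\tau)\tau^{-2}s^3$.
\end{proof}

\section{Examples in low degrees}\label{s:examples}

\subsection{$q=2$, K3 surfaces of degree six}

Here $d=6$ and $\tau=\sqrt5-2$.

\begin{proof}[Proof of Theorem A]
A general polarised K3 surface of degree six is a complete intersection of type $(2,3)$ \cite{SD}. So the first statement is the case $q=2$ of Theorem~B.

For the second we use a theorem of Maulik--Poonen \cite[Theorem 1.7]{MP}: in a smooth proper family over an irreducible separated $\ZZ_p$-scheme of finite type, the $\cO_{\CC_p}$-points at which the Picard number over $\CC_p$ exceeds that of the geometric generic fibre are nowhere dense in the $p$-adic topology. We apply it to the family of K3 surfaces over $\cB_{\ZZ_2}$, whose geometric generic fibre has Picard number one. The lifts to $\cO_{\CC_2}$ of a given pair $(Q,\sum x_i^3)$ with $Q$ admissible form a non-empty open subset of $\cB(\cO_{\CC_2})$. So this set contains a non-empty open subset on which the Picard number is one. Since $\overline\QQ$ is dense in $\CC_2$, the latter contains a pair with algebraic coefficients. The underlying point of $\cB$ has an admissible point in its closure, and Theorem~\ref{thm:lift} applies.
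\end{proof}

\begin{corollary}\label{cor:ring}
Let $S$ be a very general complex polarised K3 surface of degree six. Then
\[
\lim_{n\to\infty}\frac{h^0\bigl(S,\Sym^{5n}\Omega^1_S\otimes\cO_S(6n)\bigr)}{n^3}=22+10\sqrt5,
\]
and the $\CC$-algebra $\bigoplus_{a,b\ge0}H^0\bigl(S,\Sym^a\Omega^1_S\otimes\cO_S(b)\bigr)$ is not finitely generated.
\end{corollary}

\begin{proof}
Theorem~B gives $\vol(G+sH)=12(11+5\sqrt5)s^3$ for $0\le s\le\sqrt5-2$. Taking $s=\frac15$, we get $\vol(5L+6H)=12(11+5\sqrt5)$. The limit exists \cite[Example 11.4.7]{Laz} and equals this volume divided by $3!$. If the algebra were finitely generated, so would be its subalgebra in bidegrees $(5n,6n)$, which is the ring of invariants of a one-dimensional torus. The Hilbert function of that subalgebra would eventually be a quasi-polynomial with rational coefficients, and the limit would be rational.
\end{proof}

\begin{remark}
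For $q=2$ the residual point map $\Sigma\to S$ also exists in characteristic zero, when $S$ contains no line. It pulls $\cO_S(1)$ back to $R=3L+4H$ and has degree $R^2\cdot\Sigma/6=8$. The class $3L+4H$ spans the restriction of the second boundary ray of $\nef(S^{[2]})$, which is the source of the bound $\frac43$ in \cite[\S4.3]{GO}. So the Hilbert square sees exactly the cone $\langle H,R\rangle$. This is a single fundamental chamber for our dihedral group, and the nef cone $\langle H,N\rangle$ is the closure of a union of infinitely many such chambers.
\end{remark}

\begin{remark}
In characteristic two the proof also produces curves which approach the threshold. The pullback to $\Sigma$ of a hyperplane section of $S$ has class proportional to $H$. Applying $s_R$, then $s_Rs_Hs_R$, and so on, gives effective $1$-cycles $Z$ with
\[
-\frac{L\cdot Z}{H\cdot Z}=\frac{58}{47},\quad\frac{2728}{2207},\quad\dots\ \longrightarrow\ \sqrt5-1 .
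\]
\end{remark}

\subsection{$q=3$, Canonical surfaces of degree eight}

A complete intersection of type $(2,4)$ has $\omega_S=\cO_S(1)$, so its thresholds do not involve a choice of polarisation. Theorem~B, which now goes through characteristic three, shows that on a very general such surface the $\RR$-twisted bundle $\Omega^1_S\langle\alpha K_S\rangle$ is pseudoeffective exactly for $\alpha\ge1$, and nef exactly for $\alpha\ge\sqrt{10}-2$.

\section{Final thoughts and questions}\label{s:questions}

\subsection{K3 surfaces of other degrees}

Let $S$ be a complex K3 surface of Picard number one and degree $2t$. Suppose that $t$ is not a square and that $x^2-4ty^2=5$ has no integer solution. These are the degrees in which \cite{GO} leaves the nef cone open. Let $(a,b)$ be the minimal positive solution of $a^2-tb^2=1$. The second exceptional divisor of $S^{[2]}$ restricts to an effective divisor on $\PP(\Omega^1_S)$ whose class is proportional to $aL+2bH$ \cite[\S2]{GO}. The inequality $(L+\alpha_nH)^2\cdot(aL+2bH)\ge0$ then reads
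\begin{equation}\label{eq:general}
\alpha_n\ \ge\ \frac2a\left(\sqrt{\frac{4a^2-1}{t}}-b\right).
\end{equation}
The right-hand side is always irrational, because $tb^2(4a^2-1)=4a^4-5a^2+1$ lies strictly between $(2a^2-2)^2$ and $(2a^2-1)^2$. Theorem~A says that \eqref{eq:general} is an equality when $t=3$ and $S$ is very general.

\begin{question}
Is \eqref{eq:general} an equality for very general $S$ in all these degrees? In particular, does a very general quartic surface have $\alpha_n=\frac13(\sqrt{70}-4)$?
\end{question}

For a quartic, the role of $\Sigma$ is played by the surface of pointed bitangent lines. Its two maps to $S$ have degree six, and we know of no specialisation in which both become finite of separable degree two.

\subsection{Questions}

Our argument excludes countably many proper closed subsets of the parameter space, and it needs $q$ to be a prime power. We do not know whether either restriction is necessary.

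\begin{question}
Does every complex K3 surface of degree six and Picard number one have $\alpha_n=\sqrt5-1$?
\end{question}

\begin{question}
Does Theorem~B hold for every integer $q\ge2$?
\end{question}

\begin{thebibliography}{AH23}

\bibitem[AH21]{AH1} F.~Anella and A.~H\"oring, \emph{Twisted cotangent bundles of Hyperk\"ahler manifolds}, J. \'Ec. polytech. Math. \textbf{8} (2021); arXiv:1906.11528.

\bibitem[AH23]{AH2} F.~Anella and A.~H\"oring, \emph{The cotangent bundle of K3 surfaces of degree two}, \'Epijournal G\'eom. Alg\'ebrique, special volume in honour of C.~Voisin (2023), Article 3; arXiv:2207.09294.

\bibitem[Bal23]{Bal} J.~Baltes, \emph{Lefschetz-type theorems for the effective cone on Hyperk\"ahler varieties}, arXiv:2309.03141.

\bibitem[BM14]{BM} A.~Bayer and E.~Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. \textbf{198} (2014), 505--590.

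\bibitem[BD08]{BD} F.~Bogomolov and B.~De Oliveira, \emph{Symmetric tensors and geometry of $\PP^N$ subvarieties}, Geom. Funct. Anal. \textbf{18} (2008), 637--656.

\bibitem[BC66]{BC} R.~C.~Bose and I.~M.~Chakravarti, \emph{Hermitian varieties in a finite projective space $PG(N,q^2)$}, Canad. J. Math. \textbf{18} (1966), 1161--1182.

\bibitem[Che22]{Che} R.~Cheng, \emph{Geometry of $q$-bic hypersurfaces}, Ph.D. thesis, Columbia University, 2022; arXiv:2205.05273.

\bibitem[Cut86]{Cut} S.~D.~Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{11} (1961).

\bibitem[GO20]{GO} F.~Gounelas and J.~C.~Ottem, \emph{Remarks on the positivity of the cotangent bundle of a K3 surface}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020), Article 8; arXiv:1806.09598.

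\bibitem[Kob80]{Kob} S.~Kobayashi, \emph{The first Chern class and holomorphic symmetric tensor fields}, J. Math. Soc. Japan \textbf{32} (1980), 325--329.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Ergeb. Math. Grenzgeb. (3), vols. 48--49, Springer, 2004.

\bibitem[MP12]{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012), 2167--2206; arXiv:0907.4781.

\bibitem[Nak04]{Nak} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs, vol.~14, Math. Soc. Japan, 2004.

\bibitem[Ogu14]{Ogu} K.~Oguiso, \emph{Automorphism groups of Calabi--Yau manifolds of Picard number $2$}, J. Algebraic Geom. \textbf{23} (2014), 775--795.

\bibitem[SD74]{SD} B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. \textbf{96} (1974), 602--639.

\bibitem[Weh88]{Weh} J.~Wehler, \emph{K3-surfaces with Picard number $2$}, Arch. Math. (Basel) \textbf{50} (1988), 73--82.

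\end{thebibliography}

\end{document}
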